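\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Div}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\newtheorem{Def}{Definition}[section]
\newtheorem{thm}[Def]{Theorem}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lem}[Def]{Lemma}
\newtheorem{cor}[Def]{Corollary}
\newtheorem{rmk}[Def]{Remark}
\newtheorem*{hypS}{Hypotheses (S)}

\title{Sharpness of the Osgood Condition for the Mean-Field Limit of Deterministic Particle Systems}
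\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this article, we determine which moduli of continuity of the interaction kernel guarantee the mean-field limit for first-order particle systems without noise, when the limit density is smooth and the initial positions are independent. In every dimension $d\geq2$, these are exactly the Osgood moduli. For any other modulus, we construct an odd kernel with this modulus on the torus, together with a smooth and positive stationary density. The empirical measure of particles sampled from this density leaves it immediately, with probability tending to one. This happens along a sequence of particle numbers when $d=2,3$, and for all large particle numbers when $d\geq4$. It follows that the hypothesis on the divergence in the theorem of Jabin and Wang for bounded kernels cannot be dropped, even for kernels that are H\"older continuous of every order less than one. The proof relies on a cascade of Kuramoto instabilities, each of which triggers the next one at a larger scale.
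\end{abstract}

{\footnotesize \textbf{MSC2020 Subject Classification:} 35Q70, 35Q49, 82C22, 34C15, 35R25}

\tableofcontents

\section{Introduction}

The derivation of continuum models from large systems of interacting particles is a basic question of mathematical physics. It underlies the use of Vlasov-type equations for plasmas, of vorticity equations for ideal fluids, and of aggregation equations in collective dynamics. In each case, one expects that independent initial positions produce an empirical measure which stays close to the solution of a nonlocal transport equation. This property is known as the \emph{mean-field limit}, or as \emph{propagation of chaos}, and we refer to \cite{Golse,Jabin,Sznitman} for general accounts.

The present paper deals with deterministic first-order systems on the torus $\T^d$, namely
\begin{equation}
\label{eq:Particles}
\dot x_i(t)=\frac1N\sum_{j=1}^N K\big(x_i(t)-x_j(t)\big),\qquad i\in\{1,\dots,N\},
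\end{equation}
whose formal limit as $N\to+\infty$ is the nonlocal continuity equation
\begin{equation}
\label{eq:MF}
\partial_t\mu(t)+\Div_x\big((K*\mu(t))\,\mu(t)\big)=0 .
\end{equation}
The available results on this limit fall broadly into two groups.
\begin{itemize}
\item[$\diamond$] The first group relies on the stability of \eqref{eq:MF} among all probability measures. Following Braun and Hepp \cite{BraunHepp} and Dobrushin \cite{Dobrushin}, this covers Lipschitz kernels, and the same argument works for kernels with an Osgood modulus of continuity. Beyond that class, trajectories may branch, and the argument breaks down.
\item[$\diamond$] The second group compares the particles with a \emph{regular} solution of \eqref{eq:MF}, and reaches much rougher kernels. Structured singularities at the origin are treated for instance in \cite{Hauray,Serfaty}. For kernels without such structure, Jabin and Wang \cite{JabinWang2} proved propagation of chaos towards smooth positive solutions when $K$ and $\Div K$ are bounded, and we refer to \cite{BDJ} for a more recent approach by duality.
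\end{itemize}
In two closely related settings, boundedness of $K$ is enough: for Newtonian systems \cite{JabinWang1}, and for first-order systems with a fixed amount of noise \cite{JabinWang2,Lacker}. This raises the following question. \emph{For the system \eqref{eq:Particles}, does the mean-field limit towards a smooth solution hold for all bounded kernels, or at least for all kernels with some modulus of continuity beyond the Osgood class?} To our knowledge, the answer was not known for any such modulus.

The usual obstructions do not settle the matter. Examples of branching for \eqref{eq:MF} that start from Dirac masses say nothing about smooth densities. The instabilities exhibited by Han-Kwan and Nguyen \cite{HanKwanNguyen} take a time of order $\log N$ to become visible. The sharpness of the Osgood condition obtained by Colombo and Kumar \cite{ColomboKumar} concerns the linear continuity equation with a prescribed divergence-free field, whereas \cite{JabinWang2} rules out bounded divergence-free kernels in our problem. Finally, rough kernels may have arbitrarily fast linear instabilities, but an instability of frequency $\lambda$ saturates once the particles have moved by about $1/\lambda$. On its own, it leaves no trace in the limit.

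\bigskip

Our main contribution, Theorem \ref{thm:Main}, is a negative answer for every modulus outside the Osgood class. Given such a modulus $\omega$ and $d\geq2$, we build an odd kernel $K$ with modulus $\omega$ and a smooth positive density $f$ such that $K*f=0$. Thus $f$ is a stationary solution of \eqref{eq:MF}, and it can be taken arbitrarily close to the uniform density. Nevertheless, if the initial positions are independent with law $f$, then for every small $t>0$ the empirical measure $\mu^N(t)$ satisfies
\begin{equation*}
W_1(\mu^N(t),f)\geq c(t)>0
\end{equation*}
with probability tending to one, where $c(t)$ does not depend on $N$. The limit is taken along an explicit infinite set of values of $N$ when $d\in\{2,3\}$, and over all $N$ when $d\geq4$. Together with the classical theory, this characterises the Osgood condition, see Corollary \ref{cor:Iff}. The same example shows that weak-strong uniqueness fails for \eqref{eq:MF}, and that perturbations of $f$ tending to zero in $C^\infty$ have an effect of fixed size.

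On the technical side, the kernel is a lacunary sum of Kuramoto interactions \cite{Kuramoto}, which act alternately on the first two coordinates. The interaction of level $k$ synchronises the particles at frequency $\lambda_k$. Once this has happened, a weak transverse force deforms the density in the other coordinate and excites the frequency $\lambda_{k-1}$. The duration of this transfer is of order $\log(\lambda_{k+1})/\rho_k$, where $\rho_k$ is the growth rate of level $k$, and these durations can be made summable whenever $\omega$ is not Osgood. To follow each level through its nonlinear phase, we use the M\"obius structure of identical Kuramoto oscillators, which is due to Watanabe and Strogatz \cite{WatanabeStrogatz} and was developed in \cite{Marvel,OttAntonsen}. The general idea of chaining mechanisms at widely separated scales is familiar from fluid mechanics, see e.g. \cite{Coiculescu,Cordoba}.

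\bigskip

The article is organised as follows. In Section \ref{section:Preliminaries}, we collect standard facts on optimal transport and on solutions of \eqref{eq:MF}. In Section \ref{section:Cascade}, we construct the kernel and the density, prove the transfer from one level to the next in Proposition \ref{prop:Transfer}, and iterate it in Theorem \ref{thm:Escape}. The main results are derived in Section \ref{section:Failure}. Two appendices contain the choice of the scales and the classical stability estimate.

\section{Preliminaries}
\label{section:Preliminaries}

In this section, we fix our notation and recall the known results that are used in the sequel.

\subsection{Probability measures and optimal transport on the torus}

We write $\T^d:=(\R/2\pi\Z)^d$ and identify maps on $\T^d$ with periodic maps on $\R^d$. Densities are taken with respect to the normalised Lebesgue measure, and are identified with the measures that they define. The space $\Pcal(\T^d)$ of probability measures is endowed with the Wasserstein distances $W_1\leq W_2$, for which it is compact, see \cite[Chapter 7]{AGS}. Given a random variable $U$, we set $\|U\|:=(\E|U|^2)^{1/2}$. A prime denotes an independent copy, and $\E'$ is the expectation with respect to this copy.

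We shall need the following matching estimate, which goes back to Ajtai, Koml\'os and Tusn\'ady \cite{AKT} and follows in this form from \cite{AST}.

\begin{thm}[Optimal matching in dimension two]
\label{thm:Matching}
There exists $C>0$ such that for every $N\geq2$, the empirical measure $\nu^N$ of $N$ independent uniform points of $\T^2$ satisfies $\E[W_2^2(\nu^N,1)]\leq C(\log N)/N$.
\end{thm}

The same bound holds, with another constant, when the uniform measure is replaced by its image under a Lipschitz map of $\T^2$. This is the case for a product of two densities that are bounded from below, as one sees by inverting their distribution functions.

\subsection{Nonlocal continuity equations and particle systems}

Let $K\in C^0(\T^d,\R^d)$. By a \emph{solution} of \eqref{eq:MF}, we mean a continuous curve $\mu:[0,+\infty)\to\Pcal(\T^d)$ which satisfies the equation in the sense of distributions. The system \eqref{eq:Particles} has global solutions by Peano's theorem. They need not be unique, and the empirical measure $\mu^N(t):=\frac1N\sum_i\delta_{x_i(t)}$ of each of them solves \eqref{eq:MF}.

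\begin{prop}[Lagrangian representation]
\label{prop:Lagrangian}
Let $\mu(\cdot)$ be a solution of \eqref{eq:MF} and $\nu\in\Pcal(\T^d)$. Then there exist a random point $x$ with law $\nu$ and a random curve $\xi(\cdot)\in C^1([0,+\infty),\R^d)$ such that $Z(t):=x+\xi(t)$ has law $\mu(t)$ and
\begin{equation*}
\dot\xi(t)=(K*\mu(t))(Z(t))\quad\text{for all $t\geq0$},\qquad\|\xi(0)\|=W_2(\nu,\mu(0)).
\end{equation*}
\end{prop}

\begin{proof}
The field $(t,x)\mapsto(K*\mu(t))(x)$ is bounded and continuous. By the superposition principle \cite[Theorem 8.2.1]{AGS}, which applies after embedding the torus in a Euclidean space, $\mu(\cdot)$ is the curve of marginals of a probability measure on its integral curves. It suffices to glue this measure to an optimal plan between $\nu$ and $\mu(0)$.
\end{proof}

\begin{prop}[Compactness and existence]
\label{prop:Compactness}
Solutions of \eqref{eq:MF} are Lipschitz for $W_1$ with constant $\|K\|_\infty$. Every sequence of solutions has a subsequence which converges locally uniformly to a solution, and there is a solution starting from every initial datum.
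\end{prop}

\begin{proof}
The Lipschitz bound follows from Proposition \ref{prop:Lagrangian}. The second claim follows from the Ascoli-Arzel\`a theorem, since $K*\mu_n\to K*\mu$ uniformly whenever $\mu_n\to\mu$. The third one is obtained by approximating the datum with empirical measures.
\end{proof}

\begin{Def}[Moduli of continuity]
A \emph{modulus} is a continuous, concave and nondecreasing map $\omega:[0,+\infty)\to[0,+\infty)$ which vanishes only at $0$. It is \emph{Osgood} if $\int_0^1\dd r/\omega(r)=+\infty$. A kernel $K$ \emph{has modulus $\omega$} if $|K(x)-K(y)|\leq\omega(|x-y|)$ for all $x,y\in\R^d$.
\end{Def}

The next statement is the classical half of our characterisation. Its short proof, which is that of Dobrushin \cite{Dobrushin}, is recalled in Appendix \ref{app:Osgood}.

\begin{thm}[Stability in the Osgood framework]
\label{thm:Osgood}
Suppose that $K$ has an Osgood modulus, and let $\mu_n(\cdot)$ and $\mu(\cdot)$ be solutions of \eqref{eq:MF} such that $\mu_n(0)\to\mu(0)$. Then $W_1(\mu_n(t),\mu(t))\to0$ locally uniformly in $t$.
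\end{thm}

\section{A cascade of instabilities in the non-Osgood framework}
\label{section:Cascade}

Throughout this section, we take $d=2$ and fix a modulus $\omega$ which is not Osgood.

\subsection{Construction of the kernel and of the stationary density}

Our construction depends on frequencies $\lambda_k=2^{s_k}$, with $s_k\in\N$, and on growth rates $\rho_k$, both indexed by $k\geq1$ and subject to the following conditions.

\begin{hypS}\hfill
\begin{enumerate}
\item[$(i)$] One has $s_1\geq4$, $\rho_1\geq1$, $s_{k+1}\geq4s_k$ and $\rho_{k+1}\geq2\rho_k$. Moreover, $s_{k+1}/s_k\to+\infty$ and $\rho_{k+1}/\rho_k\to+\infty$.
\item[$(ii)$] One has $\rho_k\leq\min\{s_k^2,\lambda_k\,\omega(1/\lambda_k)\}$.
\item[$(iii)$] The times $\tau_k:=\log(\lambda_{k+1})/\rho_k$ are summable.
\end{enumerate}
\end{hypS}

The following lemma is the only place where the failure of the Osgood condition is used. Its proof is deferred to Appendix \ref{app:Scales}.

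\begin{lem}[Existence of admissible scales]
\label{lem:Scales}
There exist sequences satisfying Hypotheses \textnormal{(S)}. They can be chosen so that $(\lambda_k^{1024})$, with suitable growth rates, satisfies these hypotheses as well.
\end{lem}

Set $p(k):=1$ when $k$ is odd and $p(k):=2$ when $k$ is even, and let $q(k):=3-p(k)$. Denoting by $(e_1,e_2)$ the canonical basis, we define $K:=\sum_{k\geq1}K_k$, where
\begin{equation}
\label{eq:Kernel}
K_k(x):=-a_k\sin(\lambda_kx_{p(k)})\,e_{p(k)}-b_k\cos(\lambda_kx_{p(k)})\sin(x_{q(k)})\,e_{q(k)}
\end{equation}
with $a_k:=2\rho_k/\lambda_k$ and $b_k:=\lambda_k^{-5/4}$. Next, we fix $\alpha\in(0,1/8]$, set $\gamma_k:=2^{-\sqrt{s_ks_{k+1}}}$, and define $f(x):=f_1(x_1)f_2(x_2)$, where
\begin{equation}
\label{eq:Density}
f_p(y):=1+2\alpha\cos y+2\alpha\sum_{k\,:\,p(k)=p}\gamma_k\cos\big((\lambda_k-1)y\big).
\end{equation}

In what follows, $C$ stands for numerical constants, and $o(1)$ for quantities which tend to zero as $k\to+\infty$, uniformly with respect to the solution and to the parameter $\delta$ introduced below. Hypotheses (S) imply that
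\begin{equation}
\label{eq:Orders}
\lambda_{k-1}=\lambda_k^{o(1)},\qquad\gamma_{k-1}^{-1}=\lambda_k^{o(1)},\qquad\rho_k=\lambda_k^{o(1)},\qquad\sum_{j\leq k}\rho_j\leq2\rho_k .
\end{equation}
They also give $b_k\leq a_k$ and $a_{k+1}\leq2s_{k+1}^22^{-s_{k+1}}\leq2^{-s_k}\leq a_k/2$, whence
\begin{equation}
\label{eq:Tail}
\sum_{j\geq k}(a_j+b_j)\leq4a_k=\lambda_k^{-1+o(1)}.
\end{equation}

\begin{lem}[Basic properties of $K$ and $f$]
\label{lem:Basic}
The kernel $K$ is odd and has modulus $C\omega$. The densities $f_1,f_2$ are smooth and larger than $1/2$, their Fourier coefficients vanish at all even nonzero integers, and $K*f=0$.
\end{lem}

\begin{proof}
Each $K_k$ is odd, and $|K_k(x)-K_k(y)|\leq C\rho_k\min\{h,1/\lambda_k\}$ for $h:=|x-y|$. If $k$ is the last index such that $\lambda_k\leq1/h$, then the levels $j\leq k$ contribute at most $C\rho_kh\leq Ch\lambda_k\omega(1/\lambda_k)\leq C\omega(h)$, because $\omega(r)/r$ is nonincreasing. If $k'$ is the first index such that $\lambda_{k'}>1/h$, then by \eqref{eq:Tail} the levels $j\geq k'$ contribute at most $Ca_{k'}\leq C\omega(1/\lambda_{k'})\leq C\omega(h)$.

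As $s_{k+1}/s_k\to+\infty$, one has $\sum_k\gamma_k\lambda_k^m<+\infty$ for every $m$, so that $f$ is smooth. The lower bound follows from $\sum_k\gamma_k\leq1/2$. The nonzero frequencies in \eqref{eq:Density} are odd, whereas every frequency of $K_k$ has a component equal to $\pm\lambda_k$. Hence $K*f=0$.
\end{proof}

\subsection{Order parameters and their linearisation}

Let $\mu(\cdot)$ be a solution of \eqref{eq:MF}, represented as in Proposition \ref{prop:Lagrangian} with $\nu=f$. Thus $Z(t)=x+\xi(t)$, where the coordinates $x_1,x_2$ are independent with laws $f_1,f_2$. Omitting the time variable, we set
\begin{equation*}
m(n):=\E\big[e^{in\cdot Z}\big]\quad\text{for $n\in\Z^2$},\qquad z_k=z_k(\mu):=m(\lambda_ke_{p(k)}).
\end{equation*}
The equation of motion reads $\dot\xi=\sum_j(v_je_{p(j)}+w_je_{q(j)})$, where
\begin{equation}
\label{eq:Forces}
\begin{aligned}
v_j&:=-a_j\Im\big(\bar z_j\,e^{i\lambda_jZ_{p(j)}}\big),\\
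w_j&:=-b_j\,\E'\Big[\cos\big(\lambda_j(Z_{p(j)}-Z'_{p(j)})\big)\sin\big(Z_{q(j)}-Z'_{q(j)}\big)\Big]=-\frac{b_j}{4i}\sum_{n\in\Sigma_j}n_{q(j)}\,e^{in\cdot Z}\,\overline{m(n)},
\end{aligned}
\end{equation}
and $\Sigma_j$ consists of the four vectors $\pm\lambda_je_{p(j)}\pm e_{q(j)}$. By Lemma \ref{lem:Basic}, one has
\begin{equation}
\label{eq:Even}
|m(n)|\leq|n|\,\|\xi\|\qquad\text{whenever $n$ has an even nonzero component.}
\end{equation}
For the same reason, $\lambda_kx_{p(k)}$ is uniformly distributed modulo $2\pi$. The first of our two lemmas says that the coarse levels do not see a periodic displacement at a finer level.

\begin{lem}[Periodic displacements are invisible to coarser levels]
\label{lem:Invisible}
Let $P:\R\to\R$ be a bounded Borel function with period $2\pi/\lambda_k$, and set $D:=\|\xi-P(x_{p(k)})e_{p(k)}\|$. Then
\begin{equation*}
\sum_{j\leq l}|v_j|\leq4\rho_lD\quad\text{for all $l<k$},\qquad\text{and}\qquad\sum_{j<k}|w_j|\leq2D .
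\end{equation*}
\end{lem}

\begin{proof}
Let $j<k$ and $n\in\Sigma_j\cup\{\lambda_je_{p(j)}\}$. We claim that $\E[e^{in\cdot Z^P}]=0$, where $Z^P:=x+P(x_{p(k)})e_{p(k)}$. This expectation is a product of two factors, and we consider the one involving $x_{p(j)}$. If $p(j)\neq p(k)$, it equals $\E[e^{\pm i\lambda_jx_{p(j)}}]=0$. If $p(j)=p(k)$, it is the integral against $f_{p(j)}$ of a function whose frequencies lie in $\pm\lambda_j+\lambda_k\Z$. These are even and nonzero, which proves the claim.

Consequently $|m(n)|\leq|n|D$, so that $|v_j|\leq2\rho_jD$ and $|w_j|\leq2\lambda_j^{-1/4}D$ by \eqref{eq:Forces}. We conclude by summing over $j$.
\end{proof}

\begin{lem}[Linearised dynamics of the order parameters]
\label{lem:Linear}
For all sufficiently large $k$, it holds that
\begin{equation*}
\big|\dot z_k-\rho_kz_k-S_k\big|\leq\lambda_k^3\|\xi\|^2+\lambda_{k+2}^{-19/20},\qquad\text{where}\quad S_k:=i\lambda_k\,\E\big[e^{i\lambda_kZ_{p(k)}}w_{k+1}\big].
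\end{equation*}
\end{lem}

\begin{proof}
Write $\lambda=\lambda_k$ and $p=p(k)$. We have $\dot z_k=i\lambda\E[e^{i\lambda Z_p}\dot\xi_p]$, and $\dot\xi_p$ is the sum of the $v_j$ with $j-k$ even and of the $w_j$ with $j-k$ odd. The contribution of $v_k$ is
\begin{equation}
\label{eq:Own}
i\lambda\,\E\big[e^{i\lambda Z_p}v_k\big]=\rho_k\big(z_k-\bar z_k\,m(2\lambda e_p)\big),
\end{equation}
which differs from $\rho_kz_k$ by at most $2\rho_k\lambda^2\|\xi\|^2$ owing to \eqref{eq:Even}. For $j<k$, the contributions of $v_j$ and $w_j$ are bounded respectively by
\begin{equation*}
\lambda a_j|z_j|\max_{\pm}\big|m((\lambda\pm\lambda_j)e_p)\big|\qquad\text{and}\qquad\lambda b_j\max_{n\in\Sigma_j}|m(n)|\,|m(n+\lambda e_p)| .
\end{equation*}
The bound \eqref{eq:Even} applies to all of these frequencies. In the second case, this is because $p(j)\neq p$, so that $n$ and $n+\lambda e_p$ both have the component $\pm\lambda_j$. Each contribution is therefore at most $4\rho_j\lambda^2\|\xi\|^2$. The errors listed so far add up to at most $8\rho_k\lambda^2\|\xi\|^2\leq\lambda^3\|\xi\|^2$. The level $k+1$ contributes $S_k$, and the levels $j\geq k+2$ contribute at most $4\lambda a_{k+2}\leq\lambda_{k+2}^{-19/20}$ by \eqref{eq:Tail}.
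\end{proof}

\subsection{Transfer between scales and escape from the stationary state}

\begin{Def}[Excited measures]
\label{def:Excited}
A measure $\mu\in\Pcal(\T^2)$ is \emph{excited at level $k$} if there exists $\delta\in[\lambda_{k+1}^{-9/10},\lambda_k^{-20}]$ such that
\begin{equation*}
W_2(\mu,f)\leq\delta\qquad\text{and}\qquad|z_k(\mu)|\geq\delta^{4/3}.
\end{equation*}
\end{Def}

The next proposition is the core of the paper.

\begin{prop}[Transfer of the excitation to the next level]
\label{prop:Transfer}
There exists $k_0\geq3$ such that the following holds for all $k>k_0$. If $\mu(\cdot)$ is a solution of \eqref{eq:MF} and $\mu(0)$ is excited at level $k$, then there is a time $t_2\in[0,3\tau_k+\tau_{k-1}]$ such that $\mu(t_2)$ is excited at level $k-1$. Moreover, $|z_k(\mu(t))|\geq\lambda_{k+1}^{-6/5}$ for all $t\in[0,t_2]$.
\end{prop}

The proof is split into five steps. In Step 1, we compare the solution with a M\"obius flow as long as $|z_k|$ grows at the expected rate. In Step 2, we deduce that this growth continues until the particles are nearly synchronised. In Step 3, we check that the real part of $z_{k-1}$ is not too negative at that time. We show in Step 4 that synchronisation persists, and in Step 5 that it drives $z_{k-1}$ above the required threshold.

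\begin{proof}[Proof of Proposition \ref{prop:Transfer}]
All the inequalities below are meant for $k$ sufficiently large. We let $\delta$ be as in Definition \ref{def:Excited}, so that $\|\xi(0)\|\leq\delta$, and we abbreviate
\begin{gather*}
\lambda:=\lambda_k,\quad\Lambda:=\lambda_{k+1},\quad\ell:=\lambda_{k-1},\quad\rho:=\rho_k,\quad\tilde\rho:=\rho_{k-1},\quad a:=a_k,\quad b:=b_k,\\
z:=z_k,\quad\tilde z:=z_{k-1},\quad R:=|z|,\quad\eta:=\lambda^{-1/100}.
\end{gather*}
We also write $p:=p(k)$ and $q:=q(k)=p(k-1)$, and denote by $Y:=Z_p$ and $X:=Z_q$ the coordinates on which the levels $k$ and $k-1$ are unstable. Note that $\delta\leq\lambda^{-20}$, and that by \eqref{eq:Tail} the total velocity generated by the levels $j>k$ is at most $4a_{k+1}\leq\Lambda^{-9/10}\leq\delta$.

\paragraph{Step 1 -- Comparison with a M\"obius flow.}
One has $\delta^{4/3}\leq R(0)\leq\lambda\delta\leq\lambda^{-19}$. Let $t_1\geq0$ be the largest time such that
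\begin{equation}
\label{eq:Bootstrap}
R^2<1-\eta^2\qquad\text{and}\qquad\dot R\geq\tfrac12\rho R(1-R^2)\qquad\text{on $(0,t_1)$.}
\end{equation}
On $[0,t_1]$, the function $u:=\log\big(R^2/(1-R^2)\big)$ lies between $\frac83\log\delta$ and $2\log(1/\eta)$, and $\dot u\geq\rho$ in the interior. Hence
\begin{equation}
\label{eq:Time}
t_1\leq\frac{3\log(1/\delta)}{\rho}\leq3\tau_k\leq1\qquad\text{and}\qquad e^{9\tilde\rho t_1}\leq\delta^{-1/100},
\end{equation}
where we used that $\tilde\rho/\rho\to0$. Since $R\leq\min\{1,e^{u/2}\}$, we also have
\begin{equation}
\label{eq:IntR}
\rho\int_0^{t_1}R(s)\dd s\leq\int_{-\infty}^{2\log(1/\eta)}\min\{1,e^{u/2}\}\dd u=2+2\log(1/\eta).
\end{equation}
Moreover, for $0\leq s\leq t\leq t_1$,
\begin{equation}
\label{eq:Backward}
R(s)\leq e^{u(t)/2}e^{-\rho(t-s)/2}\leq\frac{R(t)}{\eta}e^{-\rho(t-s)/2},\qquad\text{so that}\qquad\int_0^te^{9\tilde\rho(t-s)}R(s)\dd s\leq\frac{4R(t)}{\eta\rho}.
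\end{equation}

For $y\in\R$, let $\Theta(\cdot,y)$ solve
\begin{equation*}
\partial_t\Theta=-2\rho\Im\big(\bar z(t)\,e^{i\Theta}\big),\qquad\Theta(0,y)=\lambda y,
\end{equation*}
and set $P(t,y):=\Theta(t,y)/\lambda-y$. The map $P(t,\cdot)$ has period $2\pi/\lambda$. As $|\partial_tP|\leq aR$, the first bound in \eqref{eq:Backward} gives
\begin{equation}
\label{eq:SizeP}
\|P(t,\cdot)\|_\infty\leq\frac{4R(t)}{\eta\lambda}=4\lambda^{-99/100}R(t).
\end{equation}
The function $\psi:=e^{i\Theta}$ solves the Riccati equation $\dot\psi=\rho(z-\bar z\psi^2)$. The flow of this equation leaves the closed unit disc invariant, and is holomorphic with respect to the initial datum. Since $e^{i\lambda x_p}$ is uniform on the unit circle, the mean value property yields
\begin{equation}
\label{eq:Mobius}
\E\big[e^{2i\Theta(t,x_p)}\big]=\zeta(t)^2,\qquad\text{where}\quad\zeta(t):=\E\big[e^{i\Theta(t,x_p)}\big].
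\end{equation}

We now estimate the deviation $D(t):=\|\xi(t)-P(t,x_p)e_p\|$. Observe that $|z-\zeta|\leq\lambda D$ and $\|v_k-\partial_tP\|\leq2\rho RD$. For $n\in\Sigma_k$, the independence of $x_1$ and $x_2$ gives $|m(n)|\leq|\zeta|+(\lambda+1)D\leq R+3\lambda D$, whence $|w_k|\leq bR+3D$. The levels $j<k$ contribute at most $(4\tilde\rho+2)D$ by Lemma \ref{lem:Invisible}. Therefore
\begin{equation*}
D(t)\leq\delta+\int_0^t\Big(\big(2\rho R(s)+9\tilde\rho\big)D(s)+bR(s)+\delta\Big)\dd s .
\end{equation*}
By Gr\"onwall's lemma combined with \eqref{eq:Time}, \eqref{eq:IntR} and \eqref{eq:Backward}, we obtain
\begin{equation}
\label{eq:Deviation}
D(t)\leq e^4\eta^{-4}\Big(2\delta^{99/100}+\frac{4bR(t)}{\eta\rho}\Big)\leq\delta^{9/10}+\lambda^{-6/5}R(t)
\end{equation}
for all $t\in[0,t_1]$. Here we used that $\eta^{-4}\leq\delta^{-1/500}$, that $\eta^{-5}b=\lambda^{-6/5}$, and that $\rho\to+\infty$. Together with \eqref{eq:SizeP}, this implies
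\begin{equation}
\label{eq:SizeXi}
\|\xi(t)\|\leq\delta^{9/10}+5\lambda^{-99/100}R(t).
\end{equation}

\paragraph{Step 2 -- Growth up to synchronisation.}
We claim that $\dot R\geq\frac34\rho R(1-R^2)$ at every time of $[0,t_1]$. Recall that $R\geq\delta^{4/3}\geq\Lambda^{-6/5}$ on this interval. Suppose first that $R\leq\delta^{1/2}$. By Lemma \ref{lem:Linear}, the bound $|S_k|\leq\lambda b_{k+1}$ and \eqref{eq:SizeXi}, it holds that
\begin{equation*}
|\dot z-\rho z|\leq2\lambda^3\delta^{9/5}+50\lambda^{51/50}R^2+\lambda\Lambda^{-5/4}+\Lambda^{-2}.
\end{equation*}
Each term on the right is $o(1)R$, because $\lambda^3\delta^{7/15}\leq\lambda^{-6}$, $R\leq\lambda^{-10}$ and $\lambda=\Lambda^{o(1)}$. The claim follows in this case.

Suppose now that $R\geq\delta^{1/2}$. By \eqref{eq:Mobius}, one has $|m(2\lambda e_p)-z^2|\leq4\lambda D$. Besides, $|\dot\xi_p-v_k|\leq6\tilde\rho D+\delta$ by Lemma \ref{lem:Invisible}. It thus follows from \eqref{eq:Own} and \eqref{eq:Deviation} that
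\begin{equation*}
\big|\dot z-\rho z(1-R^2)\big|\leq C\rho\lambda(D+\delta)\leq C\rho\big(\lambda\delta^{9/10}+\lambda^{-1/5}R\big)\leq C\rho\lambda^{-1/5}R .
\end{equation*}
As $1-R^2\geq\eta^2=\lambda^{-1/50}$, the claim follows again.

The function $R$ is of class $C^1$ near $t_1$. If $R(t_1)^2<1-\eta^2$, the claim would allow us to extend \eqref{eq:Bootstrap} beyond $t_1$. We conclude that
\begin{equation}
\label{eq:Sync}
R(t_1)^2=1-\eta^2 .
\end{equation}

\paragraph{Step 3 -- A one-sided bound on the next order parameter.}
By Lemma \ref{lem:Linear} at level $k-1$, at all times one has
\begin{equation}
\label{eq:Next}
\big|\dot{\tilde z}-\tilde\rho\tilde z-S\big|\leq\ell^3\|\xi\|^2+\delta,\qquad\text{where}\quad S=-i\ell b\,\E\E'\Big[e^{i\ell X}\cos\big(\lambda(Y-Y')\big)\sin(X-X')\Big].
\end{equation}
The Fourier coefficients of $f_q$ at $1$, $\ell-1$ and $\ell+1$ are respectively $\alpha$, $\alpha\gamma_{k-1}$ and $0$. Hence
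\begin{equation}
\label{eq:Beta}
-i\ell b\,\E\E'\big[e^{i\ell x_q}\sin(x_q-x_q')\big]=-i\ell b\,\alpha\,\E\big[e^{i\ell x_q}\sin x_q\big]=\tfrac12\alpha^2\gamma_{k-1}\ell b=:\beta,
\end{equation}
and $\beta=\lambda^{-5/4+o(1)}$ by \eqref{eq:Orders}. For $t\in[0,t_1]$, replacing $(X,\lambda Y)$ by $(x_q,\Theta(t,x_p))$ in the expression of $S$ produces an error of at most $C\ell b\lambda D$. By independence, the resulting quantity is $\beta|\zeta|^2\geq0$. Thus $\Re S\geq-C\ell b\lambda D$, and \eqref{eq:Deviation} and \eqref{eq:SizeXi} yield
\begin{equation*}
\frac{\dd}{\dd t}\Re\tilde z\geq\tilde\rho\Re\tilde z-C\ell^3\big(\delta^{9/10}+\lambda^{-29/20}R\big)\qquad\text{on $[0,t_1]$.}
\end{equation*}
Since $|\tilde z(0)|\leq\ell\delta$, we deduce from \eqref{eq:Time} and \eqref{eq:Backward} that
\begin{equation}
\label{eq:OneSided}
\Re\tilde z(t_1)\geq-C\ell^3\big(\delta^{89/100}+\lambda^{-29/20}\eta^{-1}\big)\geq-\lambda^{-7/5}.
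\end{equation}

\paragraph{Step 4 -- Persistence of synchronisation.}
Let $t_2$ be the first time in $[t_1,t_1+\tau_{k-1}]$ at which $|\tilde z|\geq\lambda^{-6/5}$, and set $t_2:=t_1+\tau_{k-1}$ if there is none. Our goal is to show that
\begin{equation}
\label{eq:Persist}
1-R^2\leq\lambda^{-1/50+o(1)}\qquad\text{and}\qquad\|\xi\|\leq5\lambda^{-99/100}\qquad\text{on $[t_1,t_2]$.}
\end{equation}
To this end, we freeze the periodic profile and set $\hat D(t):=\|\xi(t)-P(t_1,x_p)e_p\|$, so that $\hat D(t_1)\leq2\lambda^{-6/5}$ by \eqref{eq:Deviation}. Write $\dot\xi=v_ke_p+G$ and $\sigma:=\rho_{k-2}$. On $[t_1,t_2)$, one has $|v_{k-1}|\leq a_{k-1}|\tilde z|\leq\lambda^{-6/5}$ and $|w_k|\leq b$. Applying Lemma \ref{lem:Invisible} to the remaining coarse terms, we get
\begin{equation}
\label{eq:G}
|G|\leq6\sigma\hat D+3\lambda^{-6/5}.
\end{equation}
The force $v_k$ is of gradient type, in the sense that
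\begin{equation*}
\frac{\dd}{\dd t}R^2=-2\lambda\,\E\big[\Im(\bar ze^{i\lambda Y})\,\dot\xi_p\big]=\frac{2\lambda}{a}\E\big[v_k\dot\xi_p\big]\geq\frac\lambda a\big(\|v_k\|^2-\|G\|^2\big).
\end{equation*}
Consider then the functional $H:=\frac a\lambda(1-R^2)+\sigma\hat D^2$. By Young's inequality and \eqref{eq:G}, it satisfies
\begin{equation*}
\dot H\leq-\|v_k\|^2+\|G\|^2+2\sigma\hat D\big(\|v_k\|+\|G\|\big)\leq2\sigma^2\hat D^2+2\|G\|^2\leq C\sigma H+C\lambda^{-12/5}
\end{equation*}
on $[t_1,t_2)$. Recalling \eqref{eq:Sync} and that $a/\lambda=2\rho\lambda^{-2}$, we have $H(t_1)\leq\lambda^{-2-1/50+o(1)}$. Furthermore,
\begin{equation*}
e^{C\sigma\tau_{k-1}}=\lambda^{C\rho_{k-2}/\rho_{k-1}}=\lambda^{o(1)}.
\end{equation*}
Gr\"onwall's lemma thus gives $H\leq\lambda^{-2-1/50+o(1)}$ on $[t_1,t_2]$. This proves the first bound in \eqref{eq:Persist}. It also shows that $\hat D\leq\lambda^{-1}$, and the second bound follows from \eqref{eq:SizeP}.

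\paragraph{Step 5 -- Excitation of the next level.}
Since $\E\E'[1-\cos(\lambda(Y-Y'))]=1-R^2$, replacing the cosine by $1$ in the expression of $S$ produces an error of at most $\ell b(1-R^2)$. Replacing then $X$ by $x_q$ produces an error of at most $C\ell^2b\|\xi\|$. In view of \eqref{eq:Beta} and \eqref{eq:Persist}, we infer that
\begin{equation*}
|S-\beta|\leq b\lambda^{-1/50+o(1)}=o(1)\beta\qquad\text{and}\qquad\ell^3\|\xi\|^2+\delta\leq\lambda^{-99/50+o(1)}=o(1)\beta
\end{equation*}
on $[t_1,t_2]$. By \eqref{eq:Next}, it follows that $\frac{\dd}{\dd t}\Re\tilde z\geq\tilde\rho\Re\tilde z+\beta/2$ there. Integrating this inequality and using \eqref{eq:OneSided}, we obtain
\begin{equation*}
\Re\tilde z(t_2)+\frac{\beta}{2\tilde\rho}\geq e^{\tilde\rho(t_2-t_1)}\Big(\frac{\beta}{2\tilde\rho}-\lambda^{-7/5}\Big)=e^{\tilde\rho(t_2-t_1)}\lambda^{-5/4+o(1)}.
\end{equation*}
If $t_2=t_1+\tau_{k-1}$, the exponential equals $\lambda$, and $\Re\tilde z(t_2)\geq\lambda^{-1/4+o(1)}$. Hence $|\tilde z(t_2)|\geq\lambda^{-6/5}$ in all cases. On the other hand, $W_2(\mu(t_2),f)\leq\|\xi(t_2)\|\leq\lambda^{-9/10}$ by \eqref{eq:Persist}. As $\lambda^{-9/10}\leq\ell^{-20}$, the measure $\mu(t_2)$ is excited at level $k-1$, with parameter $\lambda^{-9/10}$.

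Finally, $t_2\leq3\tau_k+\tau_{k-1}$ by \eqref{eq:Time}. The lower bound on $|z_k|$ holds on $[0,t_1]$ because $R$ is nondecreasing there, and on $[t_1,t_2]$ by \eqref{eq:Persist}. This ends the proof.
\end{proof}

By iterating the previous result, we obtain a lower bound which does not depend on the initial level.

\begin{thm}[Escape from the stationary state]
\label{thm:Escape}
There exists $t_*>0$ with the following property. For every $t\in(0,t_*]$, there are $c(t)>0$ and $k(t)\in\N$ such that
\begin{equation*}
W_1(\mu(t),f)\geq c(t)
\end{equation*}
for every solution $\mu(\cdot)$ of \eqref{eq:MF} whose initial datum is excited at some level $n\geq k(t)$.
\end{thm}

\begin{proof}
The map $x\mapsto e^{i\lambda_jx_{p(j)}}$ is $\lambda_j$-Lipschitz and has mean zero for $f$. Since $\lambda_j\leq\lambda_{j+1}^{1/4}$, we have
\begin{equation}
\label{eq:Detect}
|z_j(\mu)|\geq\lambda_{j+1}^{-6/5}\qquad\Longrightarrow\qquad W_1(\mu,f)\geq\lambda_{j+1}^{-2}.
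\end{equation}
Let $\mu(0)$ be excited at level $n>k_0$. Equation \eqref{eq:MF} being autonomous, Proposition \ref{prop:Transfer} provides times $0=T_n\leq T_{n-1}\leq\dots\leq T_{k_0}$ such that $\mu(T_j)$ is excited at level $j$, and
\begin{equation*}
T_j\leq4\sum_{l\geq j}\tau_l,\qquad\qquad|z_j|\geq\lambda_{j+1}^{-6/5}\quad\text{on $[T_j,T_{j-1}]$ whenever $j>k_0$.}
\end{equation*}
By Definition \ref{def:Excited}, \eqref{eq:Detect} and Proposition \ref{prop:Compactness}, it holds that
\begin{equation*}
\lambda_{k_0+1}^{-2}\leq W_1(\mu(T_{k_0}),f)\leq\lambda_n^{-20}+\|K\|_\infty T_{k_0},
\end{equation*}
and so $T_{k_0}\geq t_*:=\lambda_{k_0+1}^{-2}/(2\|K\|_\infty)$. Given $t\in(0,t_*]$, use Hypothesis (S)-$(iii)$ to choose $k(t)>k_0$ such that $4\sum_{l\geq k(t)}\tau_l\leq t$. If $n\geq k(t)$, then $T_{k(t)}\leq t\leq T_{k_0}$, which means that $t\in[T_j,T_{j-1}]$ for some $j$ with $k_0<j\leq k(t)$. The conclusion follows from \eqref{eq:Detect}, with $c(t):=\lambda_{k(t)+1}^{-2}$.
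\end{proof}

\section{Failure of the mean-field limit and of weak-strong uniqueness}
\label{section:Failure}

In this section, we show that the sampling noise of independent particles is enough to start the cascade, and derive our main results.

\begin{thm}[Failure of the mean-field limit beyond the Osgood class]
\label{thm:Main}
Let $d\geq2$ and $\omega$ be a modulus which is not Osgood. Then there exist an odd kernel $K:\T^d\to\R^d$ with modulus $\omega$, a positive probability density $f\in C^\infty(\T^d)$ satisfying $K*f=0$, a time $t_*>0$, a function $c:(0,t_*]\to(0,+\infty)$ and an infinite set $\Ncal\subset\N$ for which the following hold.
\begin{enumerate}
\item[$(a)$] Let $x_1(0),\dots,x_N(0)$ be independent with law $f$, and let $t\in(0,t_*]$. On an event whose probability tends to one as $N\to+\infty$ in $\Ncal$, every solution of \eqref{eq:Particles} satisfies
\begin{equation*}
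W_1(\mu^N(t),f)\geq c(t).
\end{equation*}
When $d\geq4$, one can take $\Ncal=\N$.
\item[$(b)$] There are probability densities $f^k$ converging to $f$ in $C^\infty(\T^d)$ such that, for each $t\in(0,t_*]$ and all large $k$, every solution of \eqref{eq:MF} starting from $f^k$ satisfies $W_1(\mu(t),f)\geq c(t)$.
\item[$(c)$] There is a solution of \eqref{eq:MF} such that $\mu(0)=f$ and $W_1(\mu(t),f)\geq c(t)$ for all $t\in(0,t_*]$.
\end{enumerate}
In addition, $f$ can be chosen arbitrarily close to the uniform density in $C^\infty(\T^d)$.
\end{thm}

The proof is split into three steps. We treat random data in the plane in Step 1, prove the deterministic statements in Step 2, and pass to higher dimensions in Step 3.

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Dividing $K$ by a constant amounts to rescaling time, so it suffices to produce a kernel with modulus $C\omega$. For $d=2$, we take $K$ and $f$ as in \eqref{eq:Kernel} and \eqref{eq:Density}, with $t_*$ and $c(\cdot)$ given by Theorem \ref{thm:Escape}. The last assertion is obtained by taking $\alpha$ small.

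\paragraph{Step 1 -- Independent particles are excited.}
Define
\begin{equation*}
\Ncal:=\N\cap\bigcup_{k\geq1}\big[\lambda_k^{50},\lambda_{k+1}^2\big].
\end{equation*}
For $N\in[\lambda_k^{50},\lambda_{k+1}^2]$, the number $\delta:=N^{-9/20}$ belongs to $[\lambda_{k+1}^{-9/10},\lambda_k^{-20}]$. By Theorem \ref{thm:Matching} and Markov's inequality, one has
\begin{equation*}
\mathbb P\big(W_2(\mu^N(0),f)>\delta\big)\leq CN^{-1/10}\log N .
\end{equation*}
Moreover, $\Re z_k(\mu^N(0))$ has the same law as $\frac1N\sum_{i=1}^N\cos\theta_i$, where the angles $\theta_i$ are independent and uniform. In particular, this law does not depend on $k$. By the central limit theorem,
\begin{equation*}
\mathbb P\big(|z_k(\mu^N(0))|<\delta^{4/3}\big)\leq\mathbb P\Big(\Big|\frac1{\sqrt N}\sum_{i=1}^N\cos\theta_i\Big|<N^{-1/10}\Big)\underset{N\to+\infty}{\longrightarrow}0 .
\end{equation*}
Thus $\mu^N(0)$ is excited at level $k$ with probability tending to one. As $k\to+\infty$ when $N\to+\infty$ in $\Ncal$, item $(a)$ follows from Theorem \ref{thm:Escape}.

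\paragraph{Step 2 -- Smooth perturbations and non-uniqueness.}
Let $\varepsilon_k:=1/\lambda_{k+1}$, and let $f^k$ be the image of $f$ under the map
\begin{equation*}
x\mapsto x-\frac{2\varepsilon_k}{\lambda_k}\sin(\lambda_kx_{p(k)})\,e_{p(k)} .
\end{equation*}
These maps are diffeomorphisms which converge to the identity in $C^\infty$, because $\varepsilon_k\lambda_k^m\to0$ for every $m$. Hence $f^k\to f$ in $C^\infty(\T^2)$. Furthermore, $W_2(f^k,f)\leq\varepsilon_k$, and with $\theta$ uniform on the circle,
\begin{equation*}
z_k(f^k)=\E\big[e^{i(\theta-2\varepsilon_k\sin\theta)}\big]=\varepsilon_k+O(\varepsilon_k^2).
\end{equation*}
For large $k$, the measure $f^k$ is therefore excited at level $k$, with $\delta=\lambda_{k+1}^{-9/10}$. Item $(b)$ follows from Theorem \ref{thm:Escape}. By Proposition \ref{prop:Compactness}, there are solutions starting from the $f^k$, and any of their cluster points satisfies $(c)$.

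\paragraph{Step 3 -- Higher dimensions.}
For $d=3$, we extend $K$ by zero in the third component, and let $K$ and $f$ be independent of the third variable. The marginal of any solution on the first two coordinates solves the planar problem. Since taking marginals does not increase $W_1$, all the conclusions carry over.

For $d\geq4$, we proceed likewise with two planar systems. The first one acts on the coordinates $1,2$ and is built from $(\lambda_k)$. The second one acts on the coordinates $3,4$ and is built from $(\lambda_k^{1024})$, as allowed by Lemma \ref{lem:Scales}. We take for $f$ the product of the two densities, and keep the smaller of the two values of $t_*$ and of $c(t)$. The large integers not covered by the first system lie in intervals of the form $(\lambda_k^2,\lambda_k^{50})$. The second system covers $[\lambda_{k-1}^{51200},\lambda_k^{2048}]$, which contains this interval for large $k$ by \eqref{eq:Orders}. Hence $(a)$ holds with $\Ncal=\N$, while $(b)$ and $(c)$ are inherited from the first system.
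\end{proof}

\begin{cor}[Characterisation of the Osgood condition]
\label{cor:Iff}
Let $d\geq2$ and $\omega$ be a modulus. The following statements are equivalent.
\begin{enumerate}
\item[$(i)$] The modulus $\omega$ is Osgood.
\item[$(ii)$] For every kernel with modulus $\omega$ and every smooth positive solution $\mu(\cdot)$ of \eqref{eq:MF}, the empirical measures of \eqref{eq:Particles} with independent initial positions of law $\mu(0)$ converge in probability to $\mu(t)$ at every time $t$.
\item[$(iii)$] For every kernel with modulus $\omega$, a smooth positive solution of \eqref{eq:MF} is the only solution with its initial datum.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{thm:Osgood} and the law of large numbers show that $(i)$ implies $(ii)$ and $(iii)$. The converse implications follow from items $(a)$ and $(c)$ of Theorem \ref{thm:Main}.
\end{proof}

\begin{rmk}[On the role of the divergence]
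Given $\varepsilon>0$, take a modulus equal to $r\log^{1+\varepsilon}(1/r)$ for small $r$. The resulting kernel is odd, bounded and H\"older continuous of every order less than one, and the solution $f$ is smooth, positive and stationary. Hence the assumption $\Div K\in L^\infty$ cannot be removed from the noiseless result of \cite{JabinWang2}. Indeed, the divergence of \eqref{eq:Kernel} has Fourier coefficients of size $\rho_k\to+\infty$.
\end{rmk}

\begin{rmk}[Cases that are not covered]
Our construction needs two coordinates, and so it leaves the case $d=1$ open. The kernel is odd but is not a gradient, and we do not know whether a gradient kernel can produce the same failure. Lastly, for $d\in\{2,3\}$ we make no claim about the values of $N$ outside $\Ncal$. For these, the sampling noise and the forcing from the previous level may be of comparable size.
\end{rmk}

\addcontentsline{toc}{section}{Appendices}
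\section*{Appendices}
\setcounter{subsection}{0}
\renewcommand{\thesubsection}{\Alph{subsection}}

In this auxiliary section, we prove the two elementary statements which were postponed above.

\subsection{Proof of Lemma \ref{lem:Scales}}
\label{app:Scales}

The function $L(s):=\min\{s^2,2^s\omega(2^{-s})\}$ is nondecreasing, since $\omega$ is concave. The change of variable $r=2^{-s}$ shows that $\int_1^{+\infty}\dd s/L(s)<+\infty$, because $\omega$ is not Osgood. By Cauchy's condensation test, the numbers $h_n:=2^n/L(2^n)$ are summable. We regularise them by setting
\begin{equation*}
\bar h_n:=\sum_{j\geq1}2^{-|n-j|/2}h_j .
\end{equation*}
The sequence $(\bar h_n)$ is summable, and satisfies $\bar h_n\geq h_n$ as well as $\bar h_{n'}\leq2^{|n'-n|/2}\bar h_n$ for all $n,n'$. Choose integers $g(n)\geq2$ which tend to infinity so slowly that $\sum_n2^{g(n)}\bar h_n<+\infty$. Starting from a large integer $n_1$, define
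\begin{equation*}
n_{k+1}:=n_k+g(n_k),\qquad s_k:=2^{n_k},\qquad\rho_k:=2^{n_k}/\bar h_{n_k}.
\end{equation*}
Then $s_{k+1}/s_k=2^{g(n_k)}$ and $\rho_{k+1}/\rho_k\geq2^{g(n_k)/2}$, which gives $(i)$. Item $(ii)$ holds since $\rho_k\leq2^{n_k}/h_{n_k}=L(s_k)$. Item $(iii)$ follows from the identity $\tau_k=2^{g(n_k)}\bar h_{n_k}\log2$.

Replacing every $n_k$ by $n_k+10$ in the definitions of $s_k$ and $\rho_k$ turns $\lambda_k$ into $\lambda_k^{1024}$. It preserves the gaps $n_{k+1}-n_k$, and multiplies $\tau_k$ by at most $32$. The new sequences thus satisfy Hypotheses (S) as well. \qed

\subsection{Proof of Theorem \ref{thm:Osgood}}
\label{app:Osgood}

By the superposition principle, we can realise $\mu(\cdot)$ and $\mu_n(\cdot)$ as the marginals of random integral curves $Z$ and $Z_n$ of their velocity fields. We couple these curves optimally at time zero and lift them to $\R^d$, so that $\phi_n(t):=\E|Z(t)-Z_n(t)|$ satisfies $\phi_n(0)=W_1(\mu(0),\mu_n(0))$. By Jensen's inequality and the concavity of $\omega$, it holds that
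\begin{equation*}
\phi_n(t)\leq\phi_n(0)+\int_0^t\E\E'\big|K(Z-Z')-K(Z_n-Z_n')\big|\dd s\leq\phi_n(0)+2\int_0^t\omega(\phi_n(s))\dd s .
\end{equation*}
Since $\phi_n(0)\to0$ and $\omega$ is Osgood, Osgood's lemma shows that $\phi_n\to0$ locally uniformly. This concludes the proof, as $W_1(\mu(t),\mu_n(t))\leq\phi_n(t)$. \qed

\end{document}
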